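# A characterization of compact Shimura varieties in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth proper variety over an algebraically closed field of characteristic $p$. Suppose that $X$ carries a $p$-divisible group $G$, of codimension $c$ and dimension $d$, which is the universal deformation of each of its fibres, and that one fibre is isoclinic. We show that the canonical bundle of $X$ is ample, that all level $m$ strata are affine, and that $X$ lifts to a quotient of the bounded symmetric domain of $U(c,d)$. If $c,d\ge 2$, then up to finite étale covers $X$ is the reduction of a Shimura variety of Hodge type, and $G$ is a direct factor of the $p$-divisible group of the universal abelian scheme. There is no restriction on $p$. We also prove a uniformization theorem for arbitrary reductive groups.

## 1. Introduction

We fix a prime $p$, an algebraically closed field $k$ of characteristic $p$, and positive integers $c$ and $d$. Put $h:=c+d$ and $n:=cd$. For a $p$-divisible group $G$ we write $G^\vee$ for its Cartier dual and $\omega_G$ for the dual of $\operatorname{Lie}G$.

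**Definition 1.1.** A *complete versal family* is a pair $(X,G)$, where $X$ is a smooth, proper, connected $k$-scheme and $G$ is a $p$-divisible group over $X$ of codimension $c$ and dimension $d$, such that the Kodaira–Spencer map
$$\kappa\colon T_X\longrightarrow \mathcal Hom(\omega_G,\operatorname{Lie}G^\vee)$$
is an isomorphism.

The condition means that the completion of $X$ at each closed point $x$ is the universal deformation space of $G_x$ in characteristic $p$. In particular $\dim X=n$. We do not assume that $X$ is projective. For a $p$-divisible group $D$ over $k$, the *level $m$ stratum* $\mathfrak s_D(m)$ is the locally closed locus of points $x$ with $G_x[p^m]\cong D[p^m]$.

Versal families are the setting in which Nicole, Vasiu and Wedhorn prove the purity of level $m$ strata [NVW]. They obtain such families from unitary Shimura varieties at split primes. When the unitary group comes from a division algebra, the same construction gives complete families ([Ko], §5). It is natural to ask whether there are others, that is, whether the $p$-divisible group alone characterizes Shimura varieties in characteristic $p$.

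The question has been studied mainly for curves. For $c=d=1$, Mochizuki [Mo] and Xia [Xi] constructed canonical lifts to characteristic zero. Mochizuki's theory applies to general curves, so Shimura curves have to be singled out by more data. Xia assumes that a suitable abelian scheme is given, and Krishnamoorthy [Kr] assumes an étale correspondence without a core. In higher dimension, Madapusi and Youcis [MY] use versality to characterize the integral canonical model of a given Shimura variety. Goldring and Koskivirta [GK2] study proper schemes with a smooth surjection to a stack of zips as abstract analogues of Shimura varieties. Their Hasse invariants [GK1], which strengthen the purity of level $1$ strata, are one of our tools.

In this paper we start in characteristic $p$, with no abelian scheme, polarization or correspondence. The first result shows that a condition on one fibre forces global positivity.

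**Theorem 1.2.** *For a complete versal family $(X,G)$ the following are equivalent:*

(a) *some fibre $G_x$, $x\in X(k)$, is isoclinic;*

(b) *the Euler characteristic $\deg c_n(T_X)$ is not zero;*

(c) *the canonical bundle $K_X$ is big;*

(d) *$K_X$ is ample;*

(e) *for every $m\ge 1$, all level $m$ strata of $X$ are affine.*

Every pair $(X,G)$ descends to a countable algebraically closed subfield, so from now on we assume that $k$ is countable. Let $W:=W(k)$ and $K_0:=W[1/p]$. We fix an identification $\overline K_0=\mathbb C$. Let $\mathfrak D$ be the bounded symmetric domain of negative definite $d$-planes in a hermitian space of signature $(c,d)$.

**Corollary 1.3.** *Under the conditions of Theorem 1.2, the pair $(X,G)$ has a unique lift $(\mathcal X,\mathcal G)$ with $\mathcal X$ smooth and projective over $W$. We have $\mathcal X(\mathbb C)\cong\Gamma\backslash\mathfrak D$ for a torsion free cocompact lattice $\Gamma\subset\operatorname{Aut}(\mathfrak D)$.*

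For $N\ge3$ prime to $p$, let $\mathbf A_{g,\delta,N}$ be Mumford's moduli scheme of $g$-dimensional abelian schemes with a polarization of degree $\delta^2$ and a level $N$ structure. A *special subvariety* of its complex fibre is the image of an orbit $\mathbf H(\mathbb R)^+\cdot u$ in Siegel space, where $\mathbf H\subset \mathrm{GSp}_{2g}$ is a reductive $\mathbb Q$-subgroup through which the Hodge structure $u$ factors. These are the images of components of Shimura varieties of Hodge type. Our main result is the following.

**Theorem 1.4.** *Let $(X,G)$ be a complete versal family with an isoclinic fibre, and let $c,d\ge2$. Then $\Gamma$ is an arithmetic lattice in $PU(c,d)$. Moreover, there are a connected finite étale cover $\mathcal X'\to\mathcal X$, a finite extension $L/K_0$, and a polarized abelian scheme $\mathcal A$ with level $N$ structure over $\mathcal X'_{O_L}$ such that:*

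(a) *the pullback of $\mathcal G$ is a direct factor of $\mathcal A[p^\infty]$;*

(b) *the classifying morphism $f\colon\mathcal X'_{O_L}\to\mathbf A_{g,\delta,N}\otimes O_L$ is finite and unramified;*

(c) *the image of $f_{\mathbb C}$ is a special subvariety.*

Thus $\mathcal X'_{O_L}$ is the normalization of $\mathbf A_{g,\delta,N}\otimes O_L$ in a finite cover of a connected Shimura variety. We do not claim that $\Gamma$ is a congruence subgroup. The theorem has consequences that involve only characteristic $p$.

**Corollary 1.5.** *Under the hypotheses of Theorem 1.4, the variety $X$ is defined over a finite field, and $G$ is up to isogeny a direct factor of the $p$-divisible group of an abelian scheme over $X$.*

For a reductive group $\mathsf G$ over $\mathbb Z_p$ and a minuscule cocharacter $\mu$, the role of $p$-divisible groups is played by the $(\mathsf G,\mu)$-apertures of Drinfeld and Gardner–Madapusi [GM]. Let $\mathsf P$ be the parabolic subgroup of the Hodge filtration. The next result includes the symplectic, orthogonal and exceptional cases.

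**Theorem 1.6.** *Let $X$ be a smooth, proper, connected $k$-scheme with a versal $(\mathsf G,\mu)$-aperture. Assume that $K_X$ is big or that some zip stratum has an isolated point. Then $K_X$ is ample and all zip strata are affine. Moreover, $X$ has a smooth projective lift $\mathcal X$ over $W$ such that $\mathcal X(\mathbb C)$ is a quotient of the bounded symmetric domain dual to $(\mathsf G/\mathsf P)_{\mathbb C}$. If no irreducible factor of this domain is a ball, the quotient is arithmetic.*

Finally, the hypothesis on one fibre cannot be omitted.

**Proposition 1.7.** *Every ordinary abelian variety of dimension $n$ is the base of a complete versal family all of whose fibres are ordinary.*

Theorem 1.2 is proved in Section 2. The main point is that a complete curve inside a stratum would prevent pluricanonical forms from generating the function field. Section 3 contains the lift and its uniformization. In Section 4 we show that the monodromy of the Tate module of $\mathcal G$ is large, and we use superrigidity to build an abelian scheme on the generic fibre. In Section 5 we extend this abelian scheme over the special fibre. This needs an argument, because purity for abelian schemes fails over ramified bases. Sections 6 and 7 prove Theorem 1.6 and Proposition 1.7.

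## 2. Positivity of the canonical bundle

**(2.1) Hasse invariants.** The Dieudonné crystal of $G[p]$, evaluated on $X$, is an $F$-zip. In Subsections (2.1) and (2.2) we use only the following structure, which will occur again in Section 6.

> **(Z)** $X$ is smooth, proper and connected of dimension $n$. It carries a $\mathsf G$-zip of minuscule type $\mu$, with $\mathsf G$ connected reductive over $\mathbb F_p$. The bundle $T_X$ is associated with the Hodge $\mathsf P$-torsor and the representation $\operatorname{Lie}\mathsf G/\operatorname{Lie}\mathsf P$.

There are finitely many isomorphism classes of such zips over $k$, and they define the *zip strata* of $X$. For $\mathsf G=\mathrm{GL}_h$ these are the level $1$ strata.

The theorem of Goldring and Koskivirta ([GK1], Theorem I.1.1) applies, for every $p$, to any character $\chi$ of the Levi subgroup $\mathsf L$ that is $\mathsf L$-ample and quasi-constant. It says that on the reduced closure of each stratum of the stack of zips, a positive power of the line bundle of $\chi$ has a section whose non-vanishing locus is that stratum.

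The character $\chi$ defining $K_X$ has both properties. It is $\mathsf L$-ample because it defines the canonical bundle of $\mathsf G/\mathsf P$, which is anti-ample. For quasi-constancy, consider the form $b(x,y)=\sum_\alpha\langle\alpha,x\rangle\langle\alpha,y\rangle$, summed over all roots. Up to a fixed sign, every root $\beta$ satisfies
$$\langle\chi,\beta^\vee\rangle=\tfrac12 b(\mu,\beta^\vee)=\tfrac14\, b(\beta^\vee,\beta^\vee)\langle\beta,\mu\rangle .$$
Since $\mu$ is minuscule, this takes at most one non-zero absolute value on each orbit of the Weyl and Galois groups, as required. We obtain:

> **(H)** Let $Y\subset X$ be an integral closed subscheme, and let $S$ be the zip stratum of its generic point. Then some positive power $K_X^a|_Y$ has a section $s_Y$ with non-vanishing locus $Y\cap S$.

If $r=\dim Y\geq 1$, then
$$a\,(K_X^r\cdot Y)=K_X^{r-1}\cdot\operatorname{div}(s_Y).\tag{1}$$
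By induction all the numbers $K_X^r\cdot Y$ are non-negative. In particular $K_X$ is nef.

**(2.2) Complete curves in a stratum.** We call a vector bundle on a smooth proper connected curve $C$ *unipotent* if it is a successive extension of copies of $\mathcal O_C$. Symmetric powers and determinants of unipotent bundles are unipotent. A non-zero section of a unipotent bundle vanishes nowhere, because its leading term for such a filtration is a non-zero constant.

**Lemma 2.1.** *Assume (Z). If a zip stratum contains a complete curve, then there is a non-constant morphism $\varphi\colon C\to X$ from a smooth proper connected curve such that $\varphi^*\Omega_X$ is unipotent.*

*Proof.* Let $H$ be the automorphism group scheme of the zip that defines the stratum. A subgroup $\mathbb G_m\subset H$ would act faithfully on the $F$-zip attached to a faithful representation of $\mathsf G$. The zip isomorphisms show that the finite multiset of weights of this action is invariant under multiplication by $p$, so all the weights vanish. Hence $H$ contains no $\mathbb G_m$, and $U:=H^0_{\rm red}$ is unipotent.

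Over the normalization of the given curve, the zip is defined by an $H$-torsor $Q$. The scheme $Q/U$ is finite and surjective over this curve. Let $C$ be the normalization of a dominant component of $Q/U$. Over $C$ the torsor reduces to $U$, so every associated vector bundle is unipotent. ∎

**Proposition 2.2.** *Assume (Z) and that $K_X$ is big. Then $K_X$ is ample and all zip strata are affine.*

*Proof.* We first show that no stratum contains a complete curve. Otherwise let $\varphi\colon C\to X$ be as in Lemma 2.1. We differentiate sections along $C$, in the spirit of [EKL].

Let $0\ne s\in H^0(X,K_X^a)$, and let $e$ be the minimum of $\operatorname{ord}_{\varphi(y)}(s)$ for $y\in C(k)$. Consider the sequence of bundles of principal parts
$$0\to \operatorname{Sym}^e\Omega_X\otimes K_X^a\to\mathcal P^e(K_X^a)\to\mathcal P^{e-1}(K_X^a)\to0 ,$$
with $\mathcal P^{-1}=0$. The pullback to $C$ of the $(e-1)$-jet of $s$ vanishes at all closed points, so it is zero. The $e$-jet therefore gives a non-zero section of the unipotent bundle $\varphi^*(\operatorname{Sym}^e\Omega_X\otimes K_X^a)$. This section vanishes nowhere. Thus $\operatorname{ord}_{\varphi(y)}(s)=e$ for every $y\in C(k)$.

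Since $K_X$ is big, every element of $k(X)$ is a quotient of two sections of some $K_X^a$. (Apply Kodaira's lemma on a normal projective modification of $X$, which has the same sections.) It follows that the valuation $\operatorname{ord}_{\varphi(y)}$ of $k(X)$ is independent of $y$. A valuation has at most one centre on the separated scheme $X$. So $\varphi$ is constant, a contradiction.

Consequently $\operatorname{div}(s_Y)\neq0$ whenever $\dim Y\ge1$. By (1) and induction, $K_X^{\dim Y}\cdot Y>0$ for all $Y$. The Nakai–Moishezon criterion, which holds for proper schemes, shows that $K_X$ is ample. Each stratum is the non-vanishing locus of a section of a power of $K_X$ on a closed subscheme of $X$, so it is affine. ∎

**(2.3) Level $m$ strata.** We return to a complete versal family. Let $\mathcal{BT}_m$ be the stack over $k$ of $m$-truncated Barsotti–Tate groups of codimension $c$ and dimension $d$. The morphism $X\to\mathcal{BT}_m$ is smooth ([NVW], Section 2). We use two further known results.

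First, let $D$ have slopes $\lambda_1,\dots,\lambda_h$. Traverso's formula [Va] says that for $m\gg0$ a non-empty stratum $\mathfrak s_D(m)$ is equidimensional with
$$\dim\mathfrak s_D(m)=n-\dim\mathbf{Aut}(D[p^m])=\sum_{i<j}|\lambda_i-\lambda_j| .\tag{2}$$

Second, Brokemper [Br] proved that the rational Chow ring of $\mathcal{BT}_m$ is isomorphic to that of the Grassmannian $\mathrm{Gr}(d,h)$. The Chern classes of $\omega_G$ and $\operatorname{Lie}G^\vee$ correspond to those of the tautological subbundle and quotient bundle. Because $\kappa$ is an isomorphism, the resulting ring homomorphism
$$CH^*(\mathrm{Gr}(d,h))_{\mathbb Q}\cong CH^*(\mathcal{BT}_m)_{\mathbb Q}\longrightarrow CH^*(X)_{\mathbb Q}\tag{3}$$
sends $c_i(T_{\mathrm{Gr}})$ to $c_i(T_X)$. In degree $n$ its source is a line, spanned by $c_1(T_{\rm Gr})^n$ and also by $c_n(T_{\rm Gr})$.

**Lemma 2.3.** *The stratum $\mathfrak s_D(m)$ is closed in $\mathfrak s_D(1)$.*

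*Proof.* We use the action of the group $\mathscr H_m$ on the affine variety $\mathscr D_m$ from [Va] and [NVW], Sections 3 and 5. Locally on $X$, the stratum $\mathfrak s_D(m)$ is the pullback of an orbit $\mathscr O_m\subset\mathscr D_m$, compatibly with the reduction map $q\colon\mathscr D_m\to\mathscr D_1$.

Let $o\in\mathscr O_1$, and let $H\subset\mathscr H_m$ be the inverse image of its stabilizer. By loc. cit., $H^0_{\rm red}$ is unipotent. Orbits of unipotent groups on affine varieties are closed, so the $H$-orbit $\mathscr O_m\cap q^{-1}(o)$ is closed in $q^{-1}(o)$. The action map $\mathscr H_m\times q^{-1}(o)\to q^{-1}(\mathscr O_1)$ is faithfully flat, and the inverse image of $\mathscr O_m$ under it is closed. Hence $\mathscr O_m$ is closed in $q^{-1}(\mathscr O_1)$. ∎

**(2.4) Proof of Theorem 1.2.** Assume (a), let $D=G_x$ be isoclinic, and take $m\gg0$. By (2), the closure of the point $D[p^m]$ has codimension $n$ in $\mathcal{BT}_m$. Its pullback to $X$ is a non-zero effective zero-cycle, whose class is a rational multiple of $c_n(T_X)$ by (3). This proves (b).

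If (b) holds, then $K_X^n\ne0$ by (3). As $K_X$ is nef, it is big. Proposition 2.2 and Lemma 2.3 give (c) ⇒ (d) ⇒ (e).

Assume (e). Among the finitely many non-empty level $1$ strata, one is closed. It is affine and proper, hence finite. By (2), the fibres of $G$ at its points are isoclinic. ∎

## 3. The canonical lift

**(3.1) Lifting.** For curves, the following lemma is due to Xia [Xi]; compare also [Mo]. The idea of the proof is the same.

**Lemma 3.1.** *A complete versal family has a flat lift $(X_r,G_r)$ over $W/p^r$ for each $r\geq 1$, unique up to unique isomorphism.*

*Proof.* Suppose that $(X_r,G_r)$ is given, and let $U\subset X_r$ be an affine open subscheme with special fibre $U_1$. It has a flat lift $U'$ over $W/p^{r+1}$, unique up to isomorphism. The automorphisms of this lift are the maps $1+p^r\partial$ with $\partial\in H^0(U_1,T_X)$.

By Grothendieck's theorem ([Il], §4), the lifts of $G_r|_U$ to $U'$ exist, have no non-trivial automorphisms, and form a torsor under $H^0(U_1,\mathcal Hom(\omega_G,\operatorname{Lie}G^\vee))$. The map $\kappa$ measures the difference between the two pullbacks of $G$ to the first neighbourhood of the diagonal. By functoriality, pullback along $1+p^r\partial$ therefore translates this torsor by $\kappa(\partial)$.

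Since $\kappa$ is bijective, there is exactly one isomorphism between any two lifts of the pair $(U,G_r|_U)$. So the local lifts glue uniquely. ∎

**(3.2) Proof of Corollary 1.3.** The ample bundle $K_X$ lifts compatibly to all $X_r$. By Grothendieck's existence theorem, the formal lift and its finite flat group schemes come from a unique pair $(\mathcal X,\mathcal G)$ with $\mathcal X$ smooth and projective over $W$. The Kodaira–Spencer maps of the $G_r$ are isomorphisms by Nakayama's lemma. Hence
$$T_{\mathcal X/W}\cong\operatorname{Lie}\mathcal G\otimes\operatorname{Lie}\mathcal G^\vee .\tag{4}$$
The connected manifold $\mathcal X(\mathbb C)$ has ample canonical bundle. By Aubin and Yau it has a Kähler–Einstein metric of negative Ricci curvature.

If $c,d\ge2$, then (4) is a holomorphic structure modelled on $\mathrm{Gr}(d,h)$, an irreducible hermitian symmetric space of rank at least $2$. Kobayashi and Ochiai [KO] proved that a compact Kähler–Einstein manifold of negative Ricci curvature with such a structure is covered by the non-compact dual, which here is $\mathfrak D$.

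If $\min(c,d)=1$ and $n\ge2$, then the Grassmannian is $\mathbb P^n$, and (3) gives $2(n+1)c_2c_1^{n-2}=nc_1^n$ on $X$. Chern numbers are constant in the family $\mathcal X$. So $\mathcal X(\mathbb C)$ is a ball quotient by Yau's theorem [Ya]. For $n=1$ we use the uniformization of curves. ∎

## 4. Monodromy

In Sections 4 and 5 we assume the hypotheses of Theorem 1.4. The Tate module of $\mathcal G$ gives a representation
$$\rho\colon\Gamma\to\pi_1^{\text{ét}}(\mathcal X_{\mathbb C})\to \mathrm{GL}_h(\mathbb Z_p).$$

**(4.1) Margulis's theorems.** If $c\ne d$, then $\operatorname{Aut}(\mathfrak D)=PU(c,d)$. If $c=d$, then $\operatorname{Aut}(\mathfrak D)$ has a second component, which acts on $\mathfrak{su}(c,d)\otimes\mathbb C=\mathfrak{sl}_h$ by outer automorphisms. The group $\Gamma^0:=\Gamma\cap PU(c,d)$ is a lattice in a simple Lie group of real rank at least $2$. We use the following results ([Ma], Chapter IX, §6; [Zi], Theorems 5.1.2 and 6.1.2).

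- **(M1)** $\Gamma^0$ is arithmetic.
- **(M2)** For every finite-dimensional representation of $\Gamma^0$ in characteristic $0$, the identity component of the Zariski closure of the image is semisimple.
- **(M3)** Let $F$ be $\mathbb C$ or a finite extension of some $\mathbb Q_\ell$. If a homomorphism $\Gamma^0\to\mathrm{PGL}_h(F)$ has Zariski dense and unbounded image, then $F=\mathbb C$ and the homomorphism extends continuously to $PU(c,d)$.

**Lemma 4.1.** *The Zariski closure of $\rho(\Gamma)$ has identity component $\mathrm{SL}_h$. In particular $\det\rho$ has finite order.*

*Proof.* Let $\mathfrak m\subset\mathfrak{gl}_h(\mathbb Q_p)$ be the Lie algebra of the closure. It is semisimple by (M2).

The generic fibre of a universal deformation is ordinary, so $G_x$ is ordinary for some $x\in X(k)$. The ring $R=\widehat{\mathcal O}_{\mathcal X,x}$ is the universal deformation ring of $G_x$ over $W$, as this holds modulo $p$. By Serre–Tate theory [Ka], $R=W[[q_{ij}-1]]$, and $\mathcal G_R$ is the Kummer extension of $(\mathbb Q_p/\mathbb Z_p)^c$ by $\mu_{p^\infty}^d$ with parameters $q_{ij}$.

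Let $F$ be the fraction field of $R\otimes_W\overline K_0$. Suppose that $\prod q_{ij}^{a_{ij}}$ is a $p$-th power in $F$. By normality it is a $p$-th power in $R\otimes_WO_L$ for some finite $L/K_0$, hence in $k[[q_{ij}-1]]$. So $p$ divides every $a_{ij}$. By Kummer theory, the Galois group of $F$ acts on the Tate module through the full unipotent group $\operatorname{Hom}(\mathbb Z_p^c,\mathbb Z_p(1)^d)$. Since $\Gamma$ is dense in $\pi_1^{\text{ét}}(\mathcal X_{\mathbb C})$, the algebra $\mathfrak m$ contains the nilradical $\mathfrak n$ of a maximal parabolic subalgebra $\mathfrak p\subset\mathfrak{gl}_h$.

Let $\mathfrak a$ be the orthogonal complement of $\mathfrak m$ for the trace form. As $\mathfrak m$ is semisimple, $\mathfrak{gl}_h=\mathfrak m\oplus\mathfrak a$ and $\mathfrak a$ contains the scalars. Also $\mathfrak a\subset\mathfrak n^\perp=\mathfrak p$, so $[\mathfrak n,\mathfrak a]\subset\mathfrak n\cap\mathfrak a=0$. The centralizer of $\mathfrak n$ is $\mathbb Q_p\oplus\mathfrak n$. Thus $\mathfrak a=\mathbb Q_p$ and $\mathfrak m=\mathfrak{sl}_h$. ∎

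**(4.2) The trace field.** The entries of $\rho(\Gamma)$ generate a finitely generated field. If some trace $\operatorname{tr}\rho(\gamma)$ were not an algebraic integer, we could embed this field in a finite extension of some $\mathbb Q_\ell$ so that the trace has absolute value greater than $1$. As $\det\rho$ has finite order, the projective image would be unbounded, contradicting (M3). Hence the traces are integers of a number field $E\subset\mathbb Q_p$, which we take to be generated by them.

Let $B\subset M_h(\mathbb Q_p)$ be the $E$-span of $\rho(\Gamma)$. By Lemma 4.1, $\rho(\Gamma)$ contains a basis of $M_h(\mathbb Q_p)$. Its dual basis for the trace form lies in $B$, and every $\rho(\gamma)$ is an $O_E$-linear combination of the dual basis. So $B$ is a central simple $E$-algebra with $B\otimes_E\mathbb Q_p=M_h(\mathbb Q_p)$, and $O_E[\rho(\Gamma)]$ is an order in $B$.

Each embedding $\tau\colon E\to\mathbb C$ gives a representation $\rho_\tau\colon\Gamma\to (B\otimes_{E,\tau}\mathbb C)^\times\cong\mathrm{GL}_h(\mathbb C)$, whose Zariski closure contains $\mathrm{SL}_h$. We call $\tau$ *compact* if $\rho_\tau$ is conjugate to a unitary representation. We call $\tau$ *standard* if $\rho_\tau$ is conjugate to a homomorphism $\Gamma\to U(c,d)$ that lifts the inclusion of $\Gamma$ in $\operatorname{Aut}(\mathfrak D)$.

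**Lemma 4.2.** *We have $\Gamma\subset PU(c,d)$, and $E$ is a CM field. There is a non-compact embedding. If $\tau$ is non-compact, then $\tau$ or $\bar\tau$ is standard.*

*Proof.* The infinite group $\rho(\Gamma)$ lies in an order, so it is unbounded in $B\otimes_{\mathbb Q}\mathbb R$. Hence a non-compact $\tau$ exists.

For any such $\tau$, (M3) extends the projectivization of $\rho_\tau|_{\Gamma^0}$ to a homomorphism $\phi\colon PU(c,d)\to\mathrm{PGL}_h(\mathbb C)$. Its complexified differential is an automorphism of $\mathfrak{sl}_h$. After conjugating and possibly replacing $\tau$ by $\bar\tau$, we may assume that $\phi$ is the inclusion. For $\gamma\in\Gamma$, conjugation by $\gamma$ and conjugation by $\rho_\tau(\gamma)$ agree on $\Gamma^0$, hence on $PU(c,d)$ by Borel density. So $\gamma$ induces an inner automorphism of $\mathfrak{sl}_h$. Therefore $\gamma\in PU(c,d)$, and $\rho_\tau(\gamma)$ lifts $\gamma$. Since $|\det\rho_\tau(\gamma)|=1$, we get $\rho_\tau(\gamma)\in U(c,d)$.

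Thus every $\rho_\tau$ preserves a non-degenerate hermitian form, and so
$$\overline{\tau(\operatorname{tr}\rho(\gamma))}=\tau(\operatorname{tr}\rho(\gamma^{-1})).$$
Hence $E$ has an automorphism $e\mapsto\bar e$ which every embedding turns into complex conjugation. It is not the identity, because $\operatorname{tr}g=\operatorname{tr}g^{-1}$ does not hold on $\mathrm{SL}_h$ for $h\ge3$. ∎

Let $\mathfrak P$ be the prime of $E$ defined by $E\subset\mathbb Q_p$. We have $E_{\mathfrak P}=\mathbb Q_p$, so only one embedding $\tau_0\colon E\to\overline K_0=\mathbb C$ induces $\mathfrak P$. In particular $\bar{\mathfrak P}\ne\mathfrak P$.

**(4.3) An abelian scheme on the generic fibre.** We assemble the conjugates of $\rho$ into a variation of Hodge structure, following Simpson ([Si], §4).

**Proposition 4.3.** *For some finite $L/K_0$ there is a polarized abelian scheme $A$ over $\mathcal X_L$ with an $O_E$-action such that:*

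(a) *its homology local system is a $\Gamma$-stable $O_E$-lattice $\Lambda\subset B$;*

(b) *each $\tau$-part of $H^1_{\rm dR}(A_{\mathbb C})$ has rank $h^2$, and for compact $\tau$ its Hodge subbundle is zero or everything;*

(c) *$A[\mathfrak P^\infty]\cong\mathcal G_L^{\,h}$ and $A[\bar{\mathfrak P}^\infty]\cong(\mathcal G_L^\vee)^h$.*

*Proof.* Choose a CM type $\Phi$ consisting of compact and standard embeddings. Write $B_{\mathbb R}=\prod_{\tau\in\Phi}M_h(\mathbb C)$, normalized as in the definition of these terms. Then $\rho_\tau$ preserves the hermitian matrix $S_\tau=1$ if $\tau$ is compact, and $S_\tau=\operatorname{diag}(1_c,-1_d)$ if $\tau$ is standard. The adjoint involution $*$ of $B_{\mathbb R}$ sends $e\rho(\gamma)$ to $\bar e\rho(\gamma)^{-1}$, so it preserves $B$.

For $z\in\mathfrak D$ we define $J_z\in B_{\mathbb R}$. At a compact $\tau$ it is the scalar $i$. At a standard $\tau$ it is $i$ on $z^\perp$ and $-i$ on $z$. Left multiplication by $J_z$ is a complex structure on $B_{\mathbb R}$, and $J_{\gamma z}=\rho(\gamma)J_z\rho(\gamma)^{-1}$.

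For $\beta\in B_{\mathbb R}$ with $\beta^*=-\beta$, the form
$$\psi(x,y)=\operatorname{Tr}_{E/\mathbb Q}\operatorname{Trd}(x\beta y^*)$$
is alternating and invariant under left multiplication by $\prod_\tau U(S_\tau)$. At the base point $z_0$ we have $J_{z_0}=(iS_\tau)_\tau$. If $\beta=J_{z_0}$, then $\psi(x,J_{z_0}x)=2\sum_\tau\operatorname{tr}(x_\tau\,{}^t\bar x_\tau)$ is positive definite. We choose a skew element $\beta\in B$ so close to $J_{z_0}$ that positivity persists. By homogeneity, $\psi(x,J_zx)$ is then positive definite for all $z$.

The Hodge filtration varies holomorphically. Indeed, at a standard $\tau\in\Phi$ it consists of the matrices with columns in $z$, at $\bar\tau$ it is the annihilator of this space, and at compact embeddings it is zero or everything.

Choose a $\Gamma$-stable $O_E$-lattice $\Lambda\subset B$ on which $\psi$ is integral. We modify it at $\mathfrak P$ and $\bar{\mathfrak P}$ so that $\Lambda_{\mathfrak P}=M_h(\mathbb Z_p)$ and $\Lambda_{\bar{\mathfrak P}}$ is its $\psi$-dual. By [De], (4.4.3), we obtain a polarized abelian scheme with $O_E$-action over $\mathcal X_{\mathbb C}$. Since $\mathbb C=\overline K_0$, it descends to some $\mathcal X_L$. Properties (a) and (b) hold by construction.

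The geometric fundamental group acts on $T_{\mathfrak P}A=\Lambda_{\mathfrak P}$ as $\rho^{\oplus h}$, and the commutant of $\rho$ is $\mathbb Z_p$. Hence
$$T_{\mathfrak P}A\cong T_p\mathcal G\otimes U$$
on $\mathcal X_L$, where $U=\operatorname{Hom}_\Gamma(T_p\mathcal G,T_{\mathfrak P}A)$ is a representation of $\operatorname{Gal}(\overline K_0/L)$ of rank $h$.

Restrict to a point of $\mathcal X(W)$. There both Tate modules are Hodge–Tate with weights in $\{0,1\}$, and both weights occur in $T_p\mathcal G$. So $U$ is Hodge–Tate and all its weights are $0$. The residue field is algebraically closed, so Sen's theorem [Se] shows that the Galois action on $U$ has finite image. After enlarging $L$ it is trivial. This gives the first isomorphism in (c), and the polarization gives the second. ∎

## 5. Proof of Theorem 1.4

We will repeatedly use Tate's theorem [Ta]: over a normal noetherian integral scheme with function field of characteristic $0$, homomorphisms of $p$-divisible groups extend uniquely from the generic point.

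**(5.1) Good reduction.** The next lemma is a variant, for a single prime of $E$, of Grothendieck's criterion ([SGA7], Exposé IX, 5.13). The residue field may be imperfect.

**Lemma 5.1.** *Let $R$ be a discrete valuation ring of mixed characteristic $(0,p)$ with fraction field $F$. Let $A$ be an abelian variety over $F$ with an $O_E$-action. If $A[\mathfrak P^\infty]$ extends to a $p$-divisible group $H$ over $R$, then $A$ has good reduction.*

*Proof.* We first prove that $A$ has potentially good reduction. For this we may assume that $R$ is complete with algebraically closed residue field and that $A$ is semistable. Raynaud's uniformization ([FC], Chapters II–III) gives $A=\tilde A_F/Y$, compatibly with $O_E$. Here $\tilde A$ is an extension of an abelian scheme over $R$ by a torus $T$, and the valuation map
$$\nu\colon\tilde A(F)\to\tilde A(F)/\tilde A(R)=X_*(T)$$
is injective on the lattice $Y$. We have exact sequences
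$$0\to\tilde A[p^r]_F\to A[p^r]\to Y/p^rY\to0 ,$$
in which the fibre over the class of $y$ is the torsor of $p^r$-th roots of $y\in\tilde A(F)$.

By Tate's theorem, the $\mathfrak P$-part of the projection extends to a homomorphism $H\to Y_{\mathfrak P}\otimes\mathbb Q_p/\mathbb Z_p$. It is faithfully flat on each $p^r$-torsion subgroup, because the target is constant and the map is generically surjective. Its kernel is therefore a $p$-divisible group, which equals $\tilde A[\mathfrak P^\infty]$ by Tate's theorem.

Now suppose that the class of $y$ lies in the $\mathfrak P$-part of $Y/p^rY$. Then its torsor of roots extends over $R$. Since $H^1(R,\tilde A[p^r])=\tilde A(R)/p^r$, we get $\nu(y)\in p^rX_*(T)$. As this holds for all $r$, the injective map $\nu\otimes\mathbb Z_p$ vanishes on $Y_{\mathfrak P}$. So $Y_{\mathfrak P}=0$. The $O_E$-module $Y$ is projective, hence $Y=0$.

We return to the original $R$. By the Néron–Ogg–Shafarevich criterion we may assume that $R$ is strictly henselian, and we must show that the Galois action on $T_\ell A$ is trivial for a prime $\ell\neq p$. Let $F'/F$ be a finite Galois extension over which $A$ has good reduction, with special fibre $A_0$. The group $\operatorname{Gal}(F'/F)$ acts trivially on the residue field. So it acts on $A_0$ by $O_E$-linear automorphisms, and this action induces the one on $T_\ell A$.

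By Tate's theorem, $A_0[\mathfrak P^\infty]$ is equivariantly isomorphic to the base change of $H$, so the action on it is trivial. For $\sigma\in\operatorname{Gal}(F'/F)$, the abelian variety $A_1=(\sigma-1)A_0$ thus has $A_1[\mathfrak P^\infty]=0$. But this $p$-divisible group has height $2\dim A_1/[E:\mathbb Q]$. Hence $\sigma$ acts trivially. ∎

**(5.2) Passing to a cover.** Let $A$ be as in Proposition 4.3. By Lemma 5.1, $A[N]$ is unramified at the generic point of the special fibre of the regular scheme $\mathcal X_{O_L}$. By purity of the branch locus, it extends to a finite étale scheme over $\mathcal X_{O_L}$. The schemes $\mathcal X_{O_L}$, $X$ and $\mathcal X$ have the same finite étale covers. So there is a connected finite étale cover $\mathcal X'\to\mathcal X$ such that $A[N]$ is constant over $\mathcal X'_L$.

The special fibre $X'$, with the pullback of $G$, again satisfies the hypotheses of Theorem 1.4, and $\mathcal X'$ is its canonical lift. Let $\Gamma'\subset\Gamma$ be its lattice and $E'\subset E$ its trace field.

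We claim that $E'$ has only one standard embedding. The representations of $\Gamma'$ attached to two standard embeddings differ by a character $\epsilon$, which has finite order by Lemma 4.1. For $\gamma\in\Gamma'$, the value $\epsilon(\gamma)$ is a quotient of two eigenvalues of $\gamma$ on $\Lambda$. These eigenvalues are algebraic units congruent to $1$ modulo $N$. A root of unity congruent to $1$ modulo $N\geq3$ equals $1$. So $\epsilon=1$, and the two embeddings agree on all traces.

We replace $X$ by $X'$ and repeat the construction of Section 4. We then have:

> **(∗)** $E$ has exactly one conjugate pair of non-compact embeddings.

Keeping this $E$ and this $A$, we pass to one more finite étale cover, over which $A[N]$ is constant. To simplify notation we call this cover $\mathcal X$. Then $A$ defines a morphism $\mathcal X_L\to\mathbf A:=\mathbf A_{g,\delta,N}\otimes O_L$.

**(5.3) Extension over the special fibre.**

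**Proposition 5.2.** *The morphism $\mathcal X_L\to\mathbf A$ extends to $\mathcal X_{O_L}$.*

*Proof.* Let $Z$ be the normalization of the closure of its graph in $\mathcal X_{O_L}\times_{O_L}\mathbf A$. The projection $\pi\colon Z\to\mathcal X_{O_L}$ is an isomorphism over $L$. It is proper by the valuative criterion and Lemma 5.1, since $A[\mathfrak P^\infty]=\mathcal G_L^h$ extends over every discrete valuation ring that maps to $\mathcal X_{O_L}$. By Zariski's main theorem, it suffices to prove that the fibres of $\pi$ over closed points are finite.

Let $\mathcal A$ be the pullback to $Z$ of the universal abelian scheme. As $Z$ is normal, the $O_E$-action extends to $\mathcal A$, and Tate's theorem gives
$$\mathcal A[\mathfrak P^\infty]\cong\pi^*\mathcal G^h,\qquad\mathcal A[\bar{\mathfrak P}^\infty]\cong\pi^*(\mathcal G^\vee)^h.\tag{5}$$

Suppose that a closed fibre of $\pi$ contains a complete curve, with normalization $C$. The morphism $C\to\mathbf A$ is not constant, so $\deg\omega_{\mathcal A}|_C>0$ by the positivity of the Hodge line bundle ([MB], Chapter XI). We decompose
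$$\omega_{\mathcal A}=\bigoplus_{\mathfrak Q\mid p}\omega_{\mathfrak Q},\qquad H^1_{\rm dR}(\mathcal A/Z)=\bigoplus_{\mathfrak Q\mid p}\mathcal H_{\mathfrak Q}$$
according to the primes of $E$. We will reach a contradiction by showing that every $\omega_{\mathfrak Q}$ has degree $0$ on $C$.

For $\mathfrak Q\in\{\mathfrak P,\bar{\mathfrak P}\}$ this follows from (5). Moreover, (5) shows that $\omega_{\mathfrak P}$ has rank $hd$, with $0<hd<h^2$. So $\tau_0$ is not compact, by Proposition 4.3 (b). By (∗), all embeddings that induce a prime $\mathfrak Q\ne\mathfrak P,\bar{\mathfrak P}$ are compact.

Fix such a $\mathfrak Q$. We may assume that $L$ contains all conjugates of $E$. Put $R=O_{E,\mathfrak Q}\otimes_{\mathbb Z_p}O_L$. The module $\mathcal H_{\mathfrak Q}$ is locally projective over $R\otimes_{O_L}\mathcal O_Z$. Indeed, it is flat over $\mathcal O_Z$, so this can be checked on fibres. In characteristic $0$ it is automatic. In characteristic $p$ it holds because the Dieudonné module is torsion free over $O_{E,\mathfrak Q}\otimes_{\mathbb Z_p} W$, which is a product of discrete valuation rings.

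By Proposition 4.3 (b), the generic fibre of $\omega_{\mathfrak Q}$ is cut out by an idempotent $\varepsilon\in R[1/p]$. Let $I=R\cap\varepsilon R[1/p]$. As $R/I$ is free over $O_L$, the sheaf $I\otimes_R\mathcal H_{\mathfrak Q}$ is a subbundle of $\mathcal H_{\mathfrak Q}$. It has the same generic fibre as $\omega_{\mathfrak Q}$, so
$$\omega_{\mathfrak Q}=I\otimes_R\mathcal H_{\mathfrak Q}.\tag{6}$$

We have $R\otimes_{O_L}k=\prod_j k[t]/(t^e)$, where $j$ runs through the embeddings of the residue field of $\mathfrak Q$ into $k$. Write $\mathcal H_{\mathfrak Q}|_C=\bigoplus_j\mathcal H_j$ accordingly. The graded pieces of the conjugate filtration are the Frobenius pullbacks of those of the Hodge filtration. Hence
$$\deg\mathcal H_{\mathrm{Frob}\circ j}=p\deg\mathcal H_j .$$
Frobenius permutes the $j$ cyclically, so all these degrees vanish. Since $\mathcal H_j$ is a successive extension of $e$ copies of $\mathcal H_j/t\mathcal H_j$, the latter bundles have degree $0$ as well.

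By (6), a composition series of the $R\otimes k$-module $I\otimes k$ exhibits $\omega_{\mathfrak Q}|_C$ as a successive extension of the bundles $\mathcal H_j/t\mathcal H_j$. Its degree is therefore $0$. ∎

**(5.4) End of the proof.** The original lattice $\Gamma$ is arithmetic by (M1) and Lemma 4.2. Proposition 5.2 gives $f$ and $\mathcal A$ on the cover chosen in (5.2), and (5) gives (a).

For (b), let $v$ be a tangent vector of the special fibre with $df(v)=0$. The corresponding first order deformation of $\mathcal A[p^\infty]$ is trivial. By (5), $\kappa(v)$ is a block of its Kodaira–Spencer class, so $v=0$. Thus $f$ is unramified at all closed points, hence everywhere. Being proper, it is finite.

For (c), let $\mathbf M$ be the identity component of the Zariski closure of $\rho(\Gamma)$ in the $\mathbb Q$-group $\mathrm{GL}(B)$. It is semisimple by (M2). By (∗), $\mathbf M(\mathbb R)$ lies in the product of one group $U(c,d)$ and several compact unitary groups. By Lemma 4.1, its Lie algebra maps onto $\mathfrak{su}(c,d)$. The simple ideal complementary to the kernel is non-compact, so it maps trivially to the compact factors. Therefore $\mathbf M(\mathbb R)$ contains $SU(c,d)\times\{1\}$.

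Let $\mathbf T$ be the $\mathbb Q$-torus of elements $a\in E^\times$ with $a\bar a\in\mathbb Q^\times$, and put $\mathbf H=\mathbf M\mathbf T\subset\mathrm{GSp}(B,\psi)$. The Hodge structure at $z\in\mathfrak D$ is the homomorphism $u_z\colon\mathbb C^\times\to B_{\mathbb R}^\times$ given by $a+bi\mapsto a+bJ_z$. At compact places, $u_z(w)$ is the scalar $w$. At the remaining place, it is an element of $SU(c,d)$ times a scalar of absolute value $|w|$. So every $u_z$ factors through $\mathbf H_{\mathbb R}$, and the $u_z$ form one orbit under $\mathbf H(\mathbb R)^+$. This proves (c) and Theorem 1.4. ∎

**(5.5) Proof of Corollary 1.5.** We return to the notation of Theorem 1.4. We may assume that the cover $q\colon X'\to X$ is Galois. The Weil restriction of $\mathcal A|_{X'}$ along $q$ is an abelian scheme over $X$ whose $p$-divisible group has $q_*q^*G$ as a direct factor. The composite $G\to q_*q^*G\to G$ of the unit and the trace is multiplication by $\deg q$. This proves the assertion about $G$.

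Special subvarieties are defined over $\overline{\mathbb Q}$, and $f(X')$ is the reduced special fibre of the closure of such a subvariety. Hence $f(X')$ and its normalization $Y$ are defined over $\overline{\mathbb F}_p$. The dominant unramified morphism from $X'$ to the normal variety $Y$ is étale. Since $Y$ is proper, its finite étale cover $X'$ is defined over $\overline{\mathbb F}_p$. As $K_{X'}$ is ample, $X'$ has only finitely many automorphisms, and these are then defined over $\overline{\mathbb F}_p$. So the quotient $X$ is defined over $\overline{\mathbb F}_p$, hence over a finite field. ∎

## 6. Uniformization for other reductive groups

**(6.1) Apertures.** We need the following properties of untruncated $(\mathsf G,\mu)$-apertures over $W$-schemes on which $p$ is nilpotent. They follow from [GM], Theorems E and G, by passing to the limit over all truncation levels.

1. An aperture over $S$ has a de Rham $\mathsf G$-torsor with a Hodge reduction to $\mathsf P$. In characteristic $p$ these underlie a $\mathsf G$-zip of type $\mu$.
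2. If $S\subset S'$ is a square-zero thickening, then the $\mathsf G$-torsor extends functorially to $S'$. Lifting the aperture to $S'$ is equivalent to lifting the Hodge reduction.

Let $\mathcal T$ be the bundle associated with $\operatorname{Lie}\mathsf G/\operatorname{Lie}\mathsf P$. By property 2, lifts across a square-zero ideal $\mathcal I$ have no non-trivial automorphisms and form a torsor under $\mathcal T\otimes\mathcal I$.

If $S$ is smooth over $W/p^r$, we apply property 2 to the first neighbourhood of the diagonal. This gives a connection on the $\mathsf G$-torsor. The derivative of the Hodge reduction is a map $\kappa\colon T_S\to\mathcal T$, and we call the aperture *versal* if $\kappa$ is an isomorphism. Integral canonical models of Shimura varieties carry such apertures [MY].

**(6.2) Proof of Theorem 1.6.** Hypothesis (Z) holds. Suppose that $x$ is isolated in its zip stratum. We claim that $K_X^{\dim Y}\cdot Y>0$ for every integral closed subscheme $Y$ through $x$. If $\dim Y>0$, then $x$ does not lie in the stratum of the generic point of $Y$. So $s_Y$ vanishes at $x$, and some component of $\operatorname{div}(s_Y)$ passes through $x$. The claim follows from (1) by induction, since the other components contribute non-negatively. Taking $Y=X$, we see that $K_X$ is big.

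Under either hypothesis, Proposition 2.2 now shows that $K_X$ is ample and that the zip strata are affine.

By (6.1), the proof of Lemma 3.1 applies without change. The resulting formal lift algebraizes to a smooth projective $W$-scheme $\mathcal X$. So do its $\mathsf G$-torsor, the connection and the Hodge reduction. Since $\kappa$ is an isomorphism, the restriction of the connection form to the $\mathsf P$-torsor is a holomorphic Cartan connection on $\mathcal X(\mathbb C)$. Its model is the compact hermitian symmetric space $(\mathsf G/\mathsf P)_{\mathbb C}$.

McKay's extension of the theorem of Kobayashi and Ochiai ([MK], Theorem 1) says that a compact complex manifold with ample canonical bundle and such a Cartan connection is covered by the dual bounded domain. If this domain has no ball factor, then every simple factor of its automorphism group has real rank at least $2$. The lattice is then arithmetic by Margulis's theorem. ∎

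## 7. On families without isoclinic fibres

**(7.1) Proof of Proposition 1.7.** Let $X$ be an ordinary abelian variety of dimension $n=cd$. The group
$$\varprojlim_r H^1_{\rm fppf}(X,\mu_{p^r})=T_p\operatorname{Pic}(X)$$
is free of rank $n$ over $\mathbb Z_p$. Each of its elements defines an extension of $\mathbb Q_p/\mathbb Z_p$ by $\mu_{p^\infty}$ over $X$. A basis $(\xi_{ij})$, with $1\le i\le c$ and $1\le j\le d$, therefore defines an extension $G$ of $(\mathbb Q_p/\mathbb Z_p)^c$ by $\mu_{p^\infty}^d$.

The components of its Kodaira–Spencer map are the images of the $\xi_{ij}$ under
$$d\log\colon H^1_{\rm fppf}(X,\mu_p)\to H^0(X,\Omega_X).$$
Because $X$ is ordinary, these forms are a basis of $H^0(X,\Omega_X)$, and so they trivialize $\Omega_X$. Hence $(X,G)$ is a complete versal family, and all its fibres are ordinary. ∎

**Remark 7.1.** For $c,d\ge2$ we do not know whether a complete versal family can have a non-ordinary fibre but no isoclinic one. By Theorem 1.2 and (3), all Chern numbers of its base would vanish.
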